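\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\tchi}{\tilde\chi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
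\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title[Unitary representations of fibered surfaces]
{A universal bound for the unitary representations of the fundamental group of a fibered surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fundamental group, curve of bounded gonality, Lefschetz fibration, unitary representation, isomonodromy}
\subjclass[2020]{Primary 14F35; Secondary 14H30, 14H60, 14D20}

\begin{document}

\begin{abstract}
Let $X$ be a complex surface with a stable fibration of genus~$g$ over the projective line. We prove that the number of connected components of $\Hom(\pi_1(X),U(r))$ is bounded in terms of $g$ and~$r$ only. For $r=1$ this is a case of the geometric torsion conjecture, recently proved by Looper and Yap. As an application, we obtain a similar bound, independent of the degree, for the groups of curves of bounded gonality.
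\end{abstract}

\maketitle

\section{Introduction}

\subsection{Principal results}
The fundamental groups of trigonal curves are subject to restrictions that do not depend on the degree of the curve. A presentation of such a group in terms of the skeleton is given by Degtyarev~\cite{D1}; universal restrictions on the dihedral quotients and Alexander modules are found in \cite{D2,D3,Ucer}. The reason behind them is that the base of the ruling is rational, so that the monodromy group is a genus zero subgroup of the modular group.

One would like to know whether the rationality of the base has a similar effect when the fibers have several moduli and there is no skeleton to work with. On the abelian level, this is the geometric torsion conjecture. It was proved by Looper and Yap~\cite{LY}, see also~\cite{GG}: the torsion of a traceless abelian variety over $\C(t)$ is bounded in terms of the dimension. Here we prove a non-abelian statement of this kind.

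A \emph{stable fibration} of genus $g\ge2$ is a flat projective morphism $X\to\PP^1$ whose fibers are stable curves of genus~$g$, a generic fiber being smooth. Any holomorphic Lefschetz fibration of genus~$g$ becomes stable after the unstable rational components of its fibers are contracted. Denote by $X^\sharp$ the smooth part of~$X$ and, for $m\ge1$, let
\[
\Pi_m(X)=\pi_1(X^\sharp)\big/\{\delta^m=1\text{ for each vanishing cycle }\delta\}.
\]
Thus, $\Pi_1(X)$ is the fundamental group of~$X$ and of its resolution. One has $\Pi_m(X)=\pi_1(X^\sharp)$ if $m$ is divisible by the orders of all local fundamental groups of~$X$.

\begin{theorem}\label{th.main}
For any $g\ge2$ and $r,m\ge1$ there is a number $\beta=\beta(g,r,m)$ such that, for each stable fibration $X\to\PP^1$ of genus~$g$, the space $\Hom(\Pi_m(X),U(r))$ has at most $\beta$ connected components.
\end{theorem}

We emphasize that the number of singular fibers is not restricted; the surfaces in question do not form a bounded family.

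Theorem~\ref{th.main} is derived from a more precise statement. Let $F\subset X$ be a smooth fiber and $\cS_F$ the moduli space of stable bundles of rank~$r$ and degree~$0$ on~$F$. By~\cite{NS}, $\cS_F$ is homeomorphic to the space of classes of irreducible unitary representations of $\pi_1(F)$. Since $\Pi_m(X)$ is a quotient of $\pi_1(F)$, its irreducible unitary representations of rank~$r$ form a subset $\cR\subset\cS_F$.

\begin{theorem}\label{th.degree}
The set $\cR$ is a closed algebraic subset of~$\cS_F$. The number and the degrees of its irreducible components are bounded in terms of $g$, $r$, and~$m$.
\end{theorem}

(For the meaning of the degree, see Subsection~\ref{s.bounded}.)

\begin{corollary}\label{cor.rigid}
Up to conjugation and twisting by characters, $\Pi_m(X)$ has at most $\beta(g,r,m)$ irreducible unitary representations~$\rho$ of rank~$r$ with $H^1(\Pi_m(X);\mathfrak{sl}(\rho))=0$. In particular, an irreducible complex representation of rank~$r$ with this vanishing property has, up to the same equivalence, at most $\beta(g,r,m)$ unitary Galois conjugates.
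\end{corollary}

For $r=m=1$, Theorem~\ref{th.main} bounds the torsion of $H_1(X;\Z)$ and follows from~\cite{LY}; our proof is independent of that paper. I know of no earlier bound of this kind for $r\ge2$. (A survey of local systems on families of curves is found in~\cite{Litt}.) The theorem cannot be proved by means of the monodromy factorization alone: there are symplectic Lefschetz fibrations of genus two over the sphere with $\pi_1=\Z\oplus\Z_n$ for arbitrarily large~$n$, see~\cite{OS}.

\subsection{Curves of bounded gonality}
Let $C$ be a reduced curve in a Hirzebruch surface~$\Sigma_k$ whose class is divisible by two. Assume that $C$ meets a generic fiber at $n\ge6$ points and that all local intersection indices of~$C$ with the fibers are at most two. Then the singular points of~$C$ are of types~$\mathbf A_p$. Let
\[
G(C)=\pi_1(\Sigma_k\smallsetminus C)\big/\{\alpha^2=1\text{ for each meridian }\alpha\}.
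\]

\begin{theorem}\label{th.curves}
If all singular points of~$C$ have Milnor number at most~$\mu$, the number of connected components of $\Hom(G(C),U(r))$ is bounded in terms of $n$, $\mu$, and~$r$.
\end{theorem}

The curve $C$ may meet or contain the exceptional section. Hence, the theorem applies to plane curves of any even degree~$d$ with a point of multiplicity $d-n$ or $d-n+1$, provided that the conditions above hold after this point is blown up. (In the latter case, the exceptional divisor is added to the curve.)

\begin{remark}
Three limitations should be stated. The proof does not cover non-unitary representations or unstable fibers, and I do not know whether the dependence on~$m$ is necessary. No attempt is made to compute the constants.
\end{remark}

\subsection{The approach}
The general plan goes back to Hindry and Silverman~\cite{HS} and is also that of~\cite{LY}: each degenerate fiber makes a definite contribution, and the sum of the contributions is played against an inequality of Arakelov type. Those papers rely on the group law and on N\'eron models, neither of which exists in higher rank.

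Instead of abelian subvarieties, we use subvarieties of the moduli space of connections that are invariant under isomonodromy. (Bounding degrees by repeated differentiation is an idea of Buium and of Hrushovski and Pillay, see~\cite{HP}.) The contribution of a fiber is detected by comparing two nef extensions of the same theta bundle, one coming from a vector bundle and the other from its tensor power. That they are nef is a form of the relative Bogomolov inequality, cf.\ Moriwaki~\cite{Mo}. The key point is that they differ over each point where the monodromy acts nontrivially on the tangent space of the subvariety considered.

\subsection{Contents of the paper}
Section~\ref{S.fibrations} contains topological preliminaries. In Section~\ref{S.theta}, we study the theta bundles and compare the two extensions. Section~\ref{S.iso} describes isomonodromic deformations near a singular fiber. Theorem~\ref{th.degree} is proved in Section~\ref{S.proof}, and the other statements are derived from it in Section~\ref{S.other}.

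\section{Stable fibrations}\label{S.fibrations}

Throughout the paper, $g$, $r$, and $m$ are fixed and $\Pi=\Pi_m(X)$. Let $\PP^\circ\subset\PP^1$ be an affine open set over which the fibers are smooth, and let $F$ be the fiber over a point $b_0\in\PP^\circ$.

\subsection{The group $\Pi$}
At a node of a fiber, $X$ has a local equation $uv=t^w$, $w\ge1$, where $t$ is a parameter in the base. We call $w=w_\delta$ the \emph{width} of the corresponding vanishing cycle~$\delta$. Vanishing cycles are transported to~$F$ along arbitrary paths in~$\PP^\circ$. Let $\hat\Pi$ be the quotient of $\pi_1(F)$ by all relations $\delta^{w_\delta}=\delta^m=1$.

\begin{lemma}\label{lem.group}
The group $\Pi$ is a quotient of~$\hat\Pi$. If one member of a connected family of irreducible representations of~$\hat\Pi$ factors through~$\Pi$, so do all members.
\end{lemma}

\begin{proof}
Remove a smooth fiber $F_\infty\ne F$. By the van Kampen theorem, $\pi_1(X^\sharp\smallsetminus F_\infty)$ is the quotient of $\pi_1(F)$ by the relations $\delta^{w_\delta}=1$. Hence, $\Pi$ is the quotient of~$\hat\Pi$ by the meridian~$\gamma$ of~$F_\infty$. This element is central, as it commutes with the group of a nearby fiber. It has finite order in the homology, as $X^\sharp$ contains a complete curve meeting $F_\infty$ transversally. Therefore, in an irreducible representation, $\gamma$ is a scalar taking one of finitely many values.
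\end{proof}

\subsection{The local monodromy}\label{s.monodromy}
Let $\fX$ be the complex manifold of classes of irreducible representations $\pi_1(F)\to GL_r(\C)$. The group $\pi_1(\PP^\circ,b_0)$ acts on~$\fX$, fixing each point of $\cR\subset\fX$.

The monodromy $T$ about a singular fiber is the product of the $w_\delta$-th powers of the Dehn twists about its vanishing cycles. Pick $\rho\in\cR$. For $x\in\fX$ close to~$\rho$, the operator $x(\delta)^{w_\delta}$ has a small logarithm $\lambda_\delta(x)$, and $\lambda_\delta(\rho)=0$. The local system $T^nx$ is obtained by cutting $x$ along each~$\delta$ and regluing it by $\exp(n\lambda_\delta(x))$.

It follows that $d_\rho T=1+N$, where $N\xi$ is the infinitesimal regluing of~$\rho$ by the operators $d\lambda_\delta(\xi)$. A regluing preserves the equalities $\lambda_\delta=0$; hence, $N^2=0$. Besides, in a local chart one has
\begin{equation}\label{eq.limit}
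\lim_{n\to\infty}T^n(\rho+z\xi/n)=\rho_z,\qquad
\frac{d\rho_z}{dz}\Big|_{z=0}=N\xi,
\end{equation}
where $z$ is small and $\rho_z$ is $\rho$ reglued by $\exp(z\,d\lambda_\delta(\xi))$.

\subsection{Boundedness}\label{s.bounded}
The moduli spaces used below, and the morphisms between them, are obtained by base change from finitely many universal ones. The latter are quasi-projective over the Hilbert schemes of tricanonically embedded curves or of coverings of such curves. We fix their projective embeddings once and for all. The \emph{degree} of a closed subset of a geometric fiber is the sum of the degrees of the closures of its irreducible components.

A quantity is \emph{bounded} if it is bounded in terms of $g$, $r$, $m$ and the degrees of the subsets given. Subsets of bounded degree form finitely many algebraic families. Hence, by Noetherian induction, their ideals are generated in bounded degree, and the class of such subsets is closed under intersections, passing to singular loci, and taking preimages, closures of images, and critical loci of the universal morphisms.

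\subsection{An auxiliary covering}\label{s.cover}
The group $\pi_1(F)$ is residually a finite $p$-group for each prime~$p$, and there are finitely many essential simple closed curves in~$F$ up to homeomorphism. Hence, there is a characteristic finite quotient of $\pi_1(F)$, depending on $g$ and~$m$ only, in which the order of each such curve is divisible by~$m$. Let $F'\to F$ be the corresponding covering, and let $g'$ be the genus of~$F'$.

After a base change $B\to\PP^1$ of bounded degree, this covering is defined over the generic point and has stable reduction $X'\to B$. It extends to an admissible covering $X'\to X\times_{\PP^1}B$, see~\cite{ACV}. The vanishing cycles of~$X'$ are the components of the preimages of those of~$X$; each of them projects to a power of some~$\delta^m$. Therefore, \emph{the pull-back $\rho'$ of any $\rho\in\cR$ extends to a unitary local system on the whole of~$X'$}. (If $m=1$, one can take $X'=X$.)

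\section{Theta bundles}\label{S.theta}

\subsection{The moduli spaces}
For a coherent sheaf $G$ on a stable curve with dualizing sheaf~$\omega$, let
\[
\tchi(G)=\tfrac12\bigl(\chi(G)+\chi(G\otimes\omega)\bigr).
\]
For a vector bundle, this is the degree. We call $G$ \emph{semistable} if it is pure of dimension one, $\tchi(G)=0$, and $\tchi(G_1)\le0$ for all $G_1\subset G$. Let $M(R)\to B$ be the relative moduli space of semistable sheaves on the fibers of~$X'$ having the Hilbert polynomial of~$\cO^R$ with respect to~$\omega$. It is projective, see~\cite[I]{Si}.

For a flat family $\cG$ of sheaves of rank~$R$ on a family $f$ of stable curves, consider the class
\[
\theta(\cG)=R\det Rf_*\cO-\tfrac12\bigl(\det Rf_*\cG+\det Rf_*(\cG\otimes\omega)\bigr)
\]
on the base, written additively. The stable factors of a semistable sheaf have $\tchi=0$; hence, the automorphisms of a polystable sheaf act trivially on~$2\theta$. By Kempf's lemma (see~\cite{DN}), $2\theta$ descends to a line bundle $2\Theta$ on~$M(R)$. On each fiber of $M(R)\to B$, the class $\Theta$ is numerically a positive multiple of the polarization given by the construction of the moduli space. Indeed, for a family on a constant curve, the degree of $\det Rf_*(\cG\otimes\omega^n)$ is linear in~$n$, and the Hilbert polynomial vanishes at $n=\frac12$. Thus, $\Theta$ is relatively ample.

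\begin{lemma}\label{lem.nef}
The class $\Theta$ is nef on $M(R)$. If a section of $M(R)\to B$ has $\Theta$-degree zero, its value at a smooth fiber is represented by a unitary local system trivial on all vanishing cycles.
\end{lemma}

\begin{proof}
It suffices to consider a curve dominating~$B$. A finite covering $B_1$ of this curve carries a flat family $\cG$ of semistable sheaves. The surface $X'\times_BB_1$ has type~$\mathbf A$ singular points only, and $\cG$ is reflexive. The pull-back of~$\cG$ to the minimal resolution, taken modulo torsion, is a vector bundle~$\cV$ whose derived direct image is~$\cG$, see~\cite{AV}. The resolution is crepant, and the Riemann--Roch theorem yields
\begin{equation}\label{eq.RR}
\deg\theta(\cG)=-\ch_2(\cV).
\end{equation}

Enlarging $B_1$, we can filter $\cV$ so that each quotient $\cV_i$ is torsion free and is stable of degree zero on the geometric generic fiber. Then $\cV_i^{**}$ is slope stable with respect to a polarization close to the class of a fiber. By the Bogomolov inequality and the Hodge index theorem,
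\[
2\rk\cV_i\cdot\ch_2(\cV_i)\le2\rk\cV_i\cdot\ch_2(\cV_i^{**})\le c_1(\cV_i)^2\le0.
\]
This proves the first statement.

If the degree is zero, all these inequalities are equalities. Then $\cV_i$ is locally free, $c_1(\cV_i)$ is proportional to the class of a fiber, and $\cV_i$ has a projectively flat Hermitian metric, see~\cite{Do}. After a conformal change of the metric, the curvature is a scalar form pulled back from~$B_1$. Over any disk mapped to~$B_1$, such a connection differs from a flat one by a scalar form pulled back from the disk. Hence, it is flat on the fibers and its holonomy along each vanishing cycle is trivial.
\end{proof}

\subsection{Regluing}
Let $F_0$ be a fiber of~$X'$ and $\nu\colon\tilde F_0\to F_0$ its normalization. A local system on~$F_0$ is \emph{piecewise unitary} if its pull-back to~$\tilde F_0$ is unitary.

\begin{lemma}\label{lem.piecewise}
The vector bundle of a piecewise unitary local system is semistable. Its class in the moduli space determines the semisimplification of the local system.
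\end{lemma}

\begin{proof}
Let $G$ be a subsheaf of such a bundle~$E$, and let $\tilde G\subset\nu^*E$ be the subbundle generically equal to~$G$. For a node with preimages $x$ and~$y$, regard $\tilde G_x$ and $\tilde G_y$ as subspaces of the fiber of~$E$. Then $G$ lies in the kernel of the epimorphism $\nu_*\tilde G\to\bigoplus(\tilde G_x+\tilde G_y)$, whence
\[
\tchi(G)\le\deg\tilde G-\sum_{\text{nodes}}\Bigl(\dim(\tilde G_x+\tilde G_y)-\tfrac12\dim\tilde G_x-\tfrac12\dim\tilde G_y\Bigr)\le0.
\]
If $\tchi(G)=0$, then $\tilde G$ has degree zero, hence is flat, and $\tilde G_x=\tilde G_y$ at each node; thus, $G$ is given by a local subsystem. In particular, irreducible local systems give stable bundles. Finally, any homomorphism between two bundles as in the statement is flat, since this is so on~$\tilde F_0$.
\end{proof}

From now on, we let
\[
R=2r,\qquad\ell=3g'R,\qquad\kappa=2\ell R^{2\ell-1},\qquad Q(P)=(\End P)^{\otimes\ell}.
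\]
If $P$ is a bundle of rank~$R$ on a surface and $c_1(P)^2=0$, then
\begin{equation}\label{eq.kappa}
\ch_2Q(P)=\kappa\ch_2P.
\end{equation}
Let $M_1=M(R)$ and $M_2=M(R^{2\ell})$. On $M=M_1\times_BM_2$, denote by $\Theta_1$ the theta class of the first factor and by $\Theta_2$ the theta class of the second factor \emph{divided by~$\kappa$}. Put
\[
L=\Theta_1+\Theta_2,\qquad D=\Theta_1-\Theta_2.
\]
The classes $\Theta_1$, $\Theta_2$, and $L$ are nef, and $L$ is relatively ample.

\begin{proposition}\label{prop.strict}
Fix a unitary local system of rank~$R$ on~$\tilde F_0$ and let the gluing isomorphisms at the nodes depend algebraically on a point~$z$ of an irreducible curve. Let $P_z$ be the resulting bundles on~$F_0$. If the map $z\mapsto[P_z]\in M_1$ is not constant, then $D$ has positive degree on the closure of the curve $z\mapsto([P_z],[Q(P_z)])$ in~$M$.
\end{proposition}

\begin{proof}
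Let $\Gamma$ be the smooth projective model of the parameter curve. By Langton's theorem \cite[2.B.1]{HL}, the family extends to a flat family $\cP$ of semistable sheaves on $F_0\times\Gamma$. Let $\cV=(\nu^*\cP)^{**}$. This is a vector bundle on $\tilde F_0\times\Gamma$, constant over an open subset of~$\Gamma$. On each component, $c_1(\cV)$ is numerically a multiple of a fiber over~$\Gamma$.

For a node with preimages $x$ and~$y$, the gluing identifies the generic fibers of the bundles $\cV_x$ and~$\cV_y$ on~$\Gamma$. At each point of~$\Gamma$, this identification has elementary divisors $t^{e_1},\ldots,t^{e_R}$. Let $e(\cV)$ be the sum of all $|e_i|$ over all nodes and all points of~$\Gamma$. Define $\cV^\natural$ by the exact sequence
\[
0\to\cV^\natural\to\nu_*\cV\to\textstyle\bigoplus_{\text{nodes}}(\cV_x+\cV_y)\to0,
\]
each sum being taken in the common generic fiber. It is a flat family of pure sheaves. One has
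\begin{gather*}
\deg\theta(\nu_*\cV)=-\ch_2\cV-\tfrac12\textstyle\sum(\deg\cV_x+\deg\cV_y),\\
\textstyle\sum\deg(\cV_x+\cV_y)=\tfrac12\sum(\deg\cV_x+\deg\cV_y)+\tfrac12e(\cV),
\end{gather*}
and therefore
\begin{equation}\label{eq.degree}
\deg\theta(\cV^\natural)=-\ch_2\cV+\tfrac12e(\cV).
\end{equation}
The sheaves $\cP$ and $\cV^\natural$ have depth two and agree outside a finite set; hence, they coincide. Thus, \eqref{eq.degree} is the degree $d_1$ of~$\Theta_1$ on~$\Gamma$, and $d_1>0$ by the assumption.

Apply the same construction to $\cW=Q(\cV)$, and let $d_2$ be the degree of~$\Theta_2$ on~$\Gamma$. If $\cW^\natural$ has unstable fibers, Langton's procedure makes them semistable. Each of its steps replaces the family with the kernel of its map onto a quotient of a fiber with $\tchi<0$, and this strictly decreases $\deg\theta$. Hence,
\[
\kappa d_2\le\deg\theta(\cW^\natural),
\]
and the inequality is strict if $\cW^\natural$ has an unstable fiber.

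The exponents of~$\cW$ are the sums $\sum_{p=1}^\ell(e_{i_p}-e_{j_p})$. By the triangle inequality, $e(\cW)\le\kappa e(\cV)$. This inequality is strict unless $e(\cV)=0$, as is seen from the terms with $i_p=j_p$. In view of \eqref{eq.kappa} and~\eqref{eq.degree}, we get $d_2<d_1$ whenever $e(\cV)\ne0$.

Assume that $e(\cV)=0$. Then $\cW^\natural$ is locally free and $-\ch_2\cV=d_1>0$. Choose a component $C$ of~$\tilde F_0$ on which $-\ch_2\cV>0$. The restrictions of~$\cV$ to the curves $C\times\{z\}$ cannot all be semistable: otherwise, $-\ch_2\cV$ would be the degree of the theta class under a constant map to the moduli space of bundles on~$C$. Thus, one of these restrictions has a subbundle of slope at least $1/R$. The corresponding restriction of~$\cW$ then has a subbundle $G$ of slope at least $\ell/R=3g'$.

Let $\Delta\subset C$ be the preimage of the nodes; it consists of at most $6g'-6$ points. The sheaf $\nu_*G(-\Delta)$ embeds in the fiber of~$\cW^\natural$, and
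\[
\tchi(\nu_*G(-\Delta))=\deg G-\tfrac12|\Delta|\rk G>0.
\]
This fiber is unstable, and again $d_2<d_1$.
\end{proof}

\section{Isomonodromy}\label{S.iso}

\subsection{Invariant subvarieties}\label{s.invariant}
Let $\cC\to\PP^\circ$ be the relative moduli space of irreducible flat connections of rank~$r$ on the fibers of~$X$. It is smooth and quasi-projective. Analytically, it is the flat bundle with fiber~$\fX$. The flat structure is algebraic and is pulled back from the universal moduli space, see \cite[II, \S\S\,6--8]{Si}.

Let $K=\C(t)$ be the function field of~$\PP^1$. A point $\rho\in\cR$ defines a horizontal algebraic section of~$\cC$, and we regard $\cR$ as a set of $K$-points of the generic fiber~$\cC_K$. An irreducible closed subvariety $Y\subset\cC_K$ is \emph{invariant} if its closure $\cY\subset\cC$ is tangent to the horizontal lift $\partial$ of $d/dt$. In this case, $\cY$ is a flat subbundle of~$\cC$. If $\rho\in\cR$ is a smooth point of~$Y$, the fiber of~$\cY$ over~$b_0$ defines a smooth germ $(A,\rho)\subset\fX$ preserved by the monodromy.

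\begin{lemma}\label{lem.noninvariant}
If $Y$ is not invariant, then $Y\cap\cR$ lies in a proper closed subset of~$Y$ of bounded degree.
\end{lemma}

\begin{proof}
The derivation $\partial$ is a $K$-linear combination of finitely many universal ones. Hence, there is a finite collection of affine charts in which it takes polynomials over~$K$ of bounded degree to polynomials of bounded degree. Let $f_i$ be generators of bounded degree of the ideal of~$Y$ in such a chart. A horizontal section contained in~$Y$ satisfies the equations $\partial f_i=0$, and these equations do not all hold on~$Y$.
\end{proof}

Let $E$ be a semistable bundle of rank~$r$ and degree~$0$ on a smooth fiber of~$X$, and let $E'$ be its pull-back to a fiber of~$X'$. Put
\[
P=E'\oplus E'^*,\qquad\varphi(E)=([P],[Q(P)])\in M.
\]
This defines a $B$-morphism $\varphi$ on the open part of $\cC\times_{\PP^1}B$ where the underlying bundle is semistable. For $\rho\in\cR$, the section $\varphi(\rho)$ of~$M$ is given by flat unitary bundles on~$X'$. By Lemma~\ref{lem.piecewise} and~\eqref{eq.RR},
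\begin{equation}\label{eq.null}
\Theta_1\cdot\varphi(\rho)=\Theta_2\cdot\varphi(\rho)=0.
\end{equation}

For the rest of this section, fix an invariant subvariety~$Y$ and a point $\rho\in\cR$ at which $Y$ is smooth. (Then $Y$ is geometrically irreducible.) Let $A$ be the germ introduced above, let $U=T_\rho A$, and let $\cZ\subset M$ be the closure of the image of $\cY\times_{\PP^1}B$ under~$\varphi$.

\subsection{A local model}
Let $b\in B$ be a point not lying over~$\PP^\circ$, and let $t=e^\tau$ be a local parameter at~$b$. Write the equations of~$X'$ at the nodes of its fiber $F_0$ over~$b$ as $u_iv_i=t^{w_i}$, $i=1,\ldots,n$. Identify the fibers of~$\cC$ over the half-plane $\operatorname{Re}\tau\ll0$ with~$\fX$ by means of the flat structure; then $\varphi$ becomes a function $\varphi(\tau,x)$.

Choose a holomorphic family of representations for $x\in\fX$ close to~$\rho$. The monodromy of the pull-back $x'$ along the $i$-th vanishing cycle has the form $\exp(2\pi\sqrt{-1}\,a_i(x))$, where $a_i$ is holomorphic and $a_i(\rho)=0$.

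\begin{lemma}\label{lem.model}
There is a holomorphic map $\Phi$ from a neighborhood of $(0,\rho,1)$ in $\C\times\fX\times GL_r^n$ to~$M$ such that
\[
\varphi(\tau,x)=\Phi\bigl(e^\tau,x,(\exp(w_i\tau a_i(x)))_{i}\bigr)
\]
whenever the right hand side is defined. One has $\Phi(0,\rho,h)=([P],[Q(P)])$, where $P=E_h\oplus E_h^*$ and $E_h$ is the bundle on~$F_0$ obtained by regluing $\rho'$ at the nodes by~$h$.
\end{lemma}

\begin{proof}
Outside small neighborhoods of the nodes, $X'$ is topologically a product over the $t$-disk, and $x'$ defines a flat bundle there. Let $\mathbf e$ be a multivalued flat frame on the $i$-th neck. Then $\mathbf e\,u_i^{-a_i(x)}$ and $\mathbf e\,v_i^{a_i(x)}$ are single valued holomorphic frames near the two ends of the neck; they are defined for $t=0$ as well. Extend the bundle over the neighborhood of the node by declaring that $\mathbf e\,u_i^{-a_i(x)}h_i$ and $\mathbf e\,v_i^{a_i(x)}$ are restrictions of one holomorphic frame.

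The result is a holomorphic family of vector bundles on the fibers of~$X'$, with parameters $(t,x,h)$. Since $\log u_i+\log v_i=w_i\tau$, for $h_i=\exp(w_i\tau a_i(x))$ it is the bundle of~$x'$. At $(0,\rho,1)$, it is the bundle of~$\rho'$. By Lemma~\ref{lem.piecewise} and the openness of semistability, the associated bundles $P$ and $Q(P)$ are semistable near this point. We take for $\Phi$ their classifying map.
\end{proof}

\begin{proposition}\label{prop.bad}
Assume that the monodromy about a point of~$\PP^1$ acts nontrivially on~$U$. Then, for each $b\in B$ over this point, the fiber $\cZ_b$ contains a complete curve on which $D$ has positive degree.
\end{proposition}

\begin{proof}
Pick $\xi\in U$ with $N\xi\ne0$. Use a chart of~$\fX$ in which $A$ is linear. For small $z$ and real $\tau\to-\infty$, the points $\varphi(\tau,\rho+z\xi/\tau)\in\cZ$ converge to
\[
\Phi(0,\rho,h(z))\in\cZ_b,\qquad h_i(z)=\exp(zw_i\,da_i(\xi)).
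\]

We claim that the projection of this point to~$M_1$ varies with~$z$. Let $\epsilon$ be the ramification index of $B\to\PP^1$ at~$b$. The pull-back of $T^{\epsilon n}x$ is obtained from~$x'$ by regluing by $\exp(2\pi\sqrt{-1}\,nw_ia_i(x))$. Hence, the local system $E_{h(z)}$, regarded as a representation of $\pi_1(F')$, is the pull-back of the representation $\rho_{z'}$ in~\eqref{eq.limit}, where $z'=\epsilon z/(2\pi\sqrt{-1})$. The curve $\rho_{z'}\in\fX$ is not constant, as $N\xi\ne0$. The map $x\mapsto x'\oplus x'^*$ takes $\fX$ to semisimple representations and has finite fibers, since $x$ is a constituent of the representation induced from~$x'$. The claim now follows from Lemma~\ref{lem.piecewise}.

The regluing map $GL_r^n\to M_b$ is algebraic. It takes the Zariski closure of the arc $h(z)$ into~$\cZ_b$. Choose an irreducible curve in this closure whose image in~$M_1$ is not a point, and apply Proposition~\ref{prop.strict}.
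\end{proof}

\subsection{Jets}
A local system on~$\PP^\circ$ with unipotent local monodromy has a \emph{canonical extension} to a vector bundle on~$\PP^1$, with a logarithmic connection whose residues are nilpotent. A holomorphic section over a punctured disk extends if and only if its coordinates in a flat frame grow, in each sector, at most as a power of $|\log t|$. The construction is exact and commutes with tensor operations and base change, see \cite[II.5]{De}.

Let $A_j=\Spec(\cO_A/\mathfrak m_\rho^{j+1})$. By Subsection~\ref{s.monodromy}, the local monodromy on the algebra $\cO_A/\mathfrak m_\rho^{j+1}$ is unipotent. Denote its canonical extension by~$\cJ_j$, and let $\cU$ be the canonical extension of~$U$. Then $\cJ_j$ is a bundle of algebras, and the kernel of $\cJ_j\to\cJ_{j-1}$ is $\Sym^j\cU^*$. Over~$\PP^\circ$, the scheme $\Spec\cJ_j$ is the $j$-th infinitesimal neighborhood of the section~$\rho$ in~$\cY$.

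\begin{lemma}\label{lem.jets}
The map $\varphi$ extends to a compatible system of $B$-morphisms
\[
\varphi_j\colon\Spec\cJ_j\times_{\PP^1}B\to\cZ,\qquad j\ge0.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be a holomorphic function on~$M$ near the value of $\varphi(\rho)$ at a point~$b$ as in Lemma~\ref{lem.model}. By that lemma, $\psi(\varphi(\tau,x))$ is defined and bounded for $|x-\rho|<c/|\tau|$, where $c>0$ is small. By the Cauchy inequalities, its Taylor coefficients of order~$j$ at $x=\rho$ are $O(|\tau|^j)$. Hence, its $j$-jet is a holomorphic section of the pull-back of~$\cJ_j$ near~$b$. This gives a morphism to~$M$, which is algebraic by GAGA. It factors through~$\cZ$, since it does so generically and its source is flat over~$B$.
\end{proof}

The next lemma is our substitute for the Arakelov inequality.

\begin{lemma}\label{lem.splitting}
Assume that the local monodromy on~$U$ is nontrivial at no more than $s$ points. Then $\cU^*=\bigoplus\cO(n_i)$ with all $n_i\le s\dim U$.
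\end{lemma}

\begin{proof}
Let $n_1\ge n_2\ge\ldots$, and let $i$ be the first index with $n_i-n_{i+1}>s$; if there is none, let $i=\dim U$. The connection has at most $s$ logarithmic poles. Hence, the second fundamental form of the sum of the first $i$ summands vanishes, and this subbundle is preserved by the connection. Since the residues are nilpotent, it has degree zero. Thus, $n_i\le0$ and $n_1\le(i-1)s$.
\end{proof}

\section{Proof of Theorem~\ref{th.degree}}\label{S.proof}

In Subsections \ref{s.volume}--\ref{s.good}, $Y\subset\cC_K$ is an invariant subvariety having a smooth point in~$\cR$. Let $\cZ\subset M$ be as in Subsection~\ref{s.invariant}, let $Z$ be its geometric generic fiber, and let $k=\dim Z$. Call a point $b\in B$ \emph{bad} if $D$ has nonzero degree on some complete curve in~$\cZ_b$, and let $s$ be the number of bad points. The letters $c_i$ stand for positive constants whose inverses are bounded.

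\subsection{The volume}\label{s.volume}

\begin{proposition}\label{prop.volume}
The number $s$ is finite, and $L^{k+1}\cdot\cZ\ge c_1s$.
\end{proposition}

\begin{proof}
We can assume that $k\ge1$, as otherwise $s=0$. The bundles $P$ have trivial determinant; hence, $Z$ lies in the graph of~$Q$ over the moduli space of such bundles. The Picard group of this space is~$\Z$, see~\cite{DN}. By \eqref{eq.RR} and~\eqref{eq.kappa}, the line bundle $2\kappa D$ is trivial on the graph. Therefore, on the normalization of~$\cZ$ we can write $D\sim\sum_bD_b$, a finite sum in which $2\kappa D_b$ is a Cartier divisor supported over~$b$.

Since $L^2+D^2=2\Theta_1^2+2\Theta_2^2$ and $\Theta_1$, $\Theta_2$ are nef, we have
\[
L^{k+1}\ge-D^2L^{k-1}=\sum_b\bigl(-D_b^2L^{k-1}\bigr).
\]
The terms on the right do not change if a multiple of a fiber is added to~$L$, which makes $L$ ample. Cut the normalization by $k-1$ general members of a large multiple of this ample class. The result is a normal surface with connected fibers over~$B$. By Zariski's lemma, each term is nonnegative, and it vanishes only if $D_b$ is a multiple of the fiber. At a bad point, $D_b$ is not such a multiple. It remains to note that each term lies in $(2\kappa)^{-k-1}\Z$ and $k$ is bounded.
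\end{proof}

\subsection{The case $s>0$}
We use the following theorem of Skoda~\cite{Sk} and Waldschmidt~\cite{Wa}: if a hypersurface of degree~$d$ in~$\PP^k$, in characteristic zero, has multiplicity at least~$j$ at each point of a finite set, then this set lies on a hypersurface of degree at most $kd/j$. Since the forms of given degree constitute a finite dimensional space, the statement holds for infinite sets as well.

\begin{proposition}\label{prop.cut}
If $s>0$, then $Y\cap\cR$ lies in a proper closed subset of~$Y$ of bounded degree.
\end{proposition}

\begin{proof}
Note that $k\ge1$. Let $\mathbf f$ be the class of a fiber of $\cZ\to B$, and let
\[
a=\frac{L^{k+1}}{2(k+1)L^k\mathbf f},
\]
the intersection numbers being taken on~$\cZ$. The degree $L^k\mathbf f$ of~$Z$ is bounded; hence, $a\ge c_2s$ by Proposition~\ref{prop.volume}. By Siu's criterion \cite[Theorem 2.2.15]{La}, the class $L-a\mathbf f$ is big. Fix a nonzero section $\sigma$ of $q(L-a\mathbf f)$ on~$\cZ$, where $q$ is sufficiently divisible. We have no control over~$q$.

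The points of~$Y$ at which $Y$ is singular, $\varphi\colon Y\to Z$ is undefined or not smooth, or the image is singular in~$Z$ lie in a proper closed subset of bounded degree. Let $\rho\in Y\cap\cR$ be any other point, and let $j$ be the order of vanishing of $\sigma|_Z$ at $\varphi(\rho)$. Then $j$ is also the order of $\varphi^*\sigma$ at~$\rho$. Hence, $\varphi_j^*\sigma$ is nonzero and, if $j>0$, one has $\varphi_{j-1}^*\sigma=0$, see Lemma~\ref{lem.jets}. In view of~\eqref{eq.null}, $\varphi_j^*\sigma$ is a nonzero homomorphism from a line bundle of degree $qa$ on~$B$ to the pull-back of $\Sym^j\cU^*$.

By Proposition~\ref{prop.bad}, the local monodromy on~$U$ is nontrivial at no more than $s$ points. Lemma~\ref{lem.splitting} now gives
\[
c_2qs\le qa\le js\dim U\cdot\deg(B/\PP^1).
\]
The number $s$ cancels, and we obtain $j\ge c_3q$.

Take a bounded multiple $q_1L$ very ample on~$Z$, and a finite linear projection $p\colon Z\to\PP^k$. The push-forward of the divisor of $\sigma|_Z$ has degree $(q/q_1)\deg p$. Its multiplicity at each of the points $p(\varphi(\rho))$ is at least~$c_3q$. By the Skoda--Waldschmidt theorem, all these points lie on a hypersurface of degree at most $k\deg p/(c_3q_1)$, which is bounded. Its preimage is a proper subset of~$Y$.

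The subset obtained is defined over~$\bar K$. However, the forms of given degree vanishing on the set $Y\cap\cR$ of $K$-points have a basis over~$K$. Hence, the subset can be chosen over~$K$.
\end{proof}

\subsection{The case $s=0$}\label{s.good}

\begin{proposition}\label{prop.good}
Assume that $s=0$, and let $\rho\in\cR$ be a smooth point of~$Y$. Let $Y_0$ be the irreducible component through~$\rho$ of the fiber of~$\cY$ over~$b_0$. Let $W\subset\cS_F$ be the closure of the set of stable bundles underlying the points of~$Y_0$. Then $\rho\in W\subset\cR$.
\end{proposition}

\begin{proof}
The bundle of~$\rho$ is stable; hence, $\rho\in W$. By Proposition~\ref{prop.bad}, all local monodromies on~$U$ are trivial. Since the base is~$\PP^1$, the bundle $\cU$ is trivial, and so is each~$\cJ_j$, as an iterated extension of trivial bundles. Evaluation at~$b_0$ identifies the algebra of global sections of~$\cJ_j$ with $\cO_A/\mathfrak m_\rho^{j+1}$. Thus, $\Spec\cJ_j=\PP^1\times A_j$.

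Now, Lemma~\ref{lem.jets} gives compatible morphisms $B\times A_j\to\cZ$, that is, a morphism from $\Spec\hat\cO_A$ to the scheme of sections of $\cZ\to B$. Its image lies in an irreducible component $\mathcal H$ of this scheme. By~\eqref{eq.null}, all sections in~$\mathcal H$ have $\Theta_1$-degree zero.

Pick $b\in B$ over~$b_0$. The composition of $\Spec\hat\cO_A\to\mathcal H$ and the evaluation at~$b$ is the formal germ of $\varphi|_{Y_0}$. Hence, the values at~$b$ of the sections in~$\mathcal H$ contain a dense open subset of the closure of $\varphi(Y_0)$. Apply Lemma~\ref{lem.nef}: for a generic bundle in~$W$, the corresponding unitary representation~$x$ has the property that $x'$ is trivial on all vanishing cycles of~$X'$. By continuity, this is true for all $x\in W$.

It follows that, for each vanishing cycle $\delta$ of~$X$, a fixed power of $x(\delta)$ is the identity on~$W$. Since $W$ is connected, $x(\delta)$ is conjugate to $\rho(\delta)$. Thus, each $x\in W$ factors through~$\hat\Pi$ and, by Lemma~\ref{lem.group}, through~$\Pi$.
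\end{proof}

\subsection{End of the proof}
We show by induction on $\dim Y$ that, for any closed subset $Y\subset\cC_K$, the set $Y\cap\cR$ is covered by a bounded number of irreducible closed subvarieties $W\subset\cS_F$, each of bounded degree and contained in~$\cR$.

One can assume $Y$ irreducible. Its singular locus is taken care of by the induction hypothesis; hence, one can also assume that $Y$ has a smooth point in~$\cR$. If $Y$ is not invariant, or if it is invariant and $s>0$, then Lemma~\ref{lem.noninvariant} or Proposition~\ref{prop.cut} replaces $Y$ with a subset of smaller dimension and bounded degree.

In the remaining case, Proposition~\ref{prop.good} applies. The degree of the fiber of~$\cY$ over~$b_0$ does not exceed that of~$Y$, since the projective closure of~$\cY$ is flat over~$\PP^\circ$. Hence, the number and the degrees of the components $Y_0$, and of the corresponding varieties~$W$, are bounded.

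For $Y=\cC_K$, whose dimension and degree are bounded in terms of $g$ and~$r$, this is the statement of the theorem.\qed

\section{Proof of the other statements}\label{S.other}

\subsection{Proof of Theorem~\ref{th.main}}
A unitary representation of rank~$r$ is a direct sum of irreducible ones. Apply Theorem~\ref{th.degree} in all ranks up to~$r$. Choose irreducible components $W_1,\ldots,W_p$ of the resulting sets, with repetitions allowed and with the ranks adding up to~$r$. The representations equivalent to $\rho_1\oplus\ldots\oplus\rho_p$, $\rho_i\in W_i$, form a connected subset of $\Hom(\Pi,U(r))$, since each $W_i$ and the unitary groups are connected. The number of these subsets is bounded, and they cover the space.\qed

\subsection{Proof of Corollary~\ref{cor.rigid}}
Let $\rho$ be a unitary representation as in the statement. By Weil's rigidity theorem, any unitary representation close to~$\rho$ is conjugate to a twist of~$\rho$ by a character close to the trivial one. Hence, the conjugates of the unitary twists of~$\rho$ form an open subset of $\Hom(\Pi,U(r))$. This subset is also compact, so it is a union of components, and Theorem~\ref{th.main} applies. Irreducibility and the vanishing of cohomology are preserved by the automorphisms of~$\C$.\qed

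\subsection{Proof of Theorem~\ref{th.curves}}
Let $X\to\Sigma_k$ be the double covering ramified at~$C$. A fiber of $X\to\PP^1$ is either an irreducible curve with at most nodes or a union of two rational curves meeting transversally at $n/2\ge3$ points. Thus, $X$ is a stable fibration of genus $n/2-1$, and all widths are at most $\mu+1$. For $m=(\mu+1)!$, the group $\Pi=\Pi_m(X)=\pi_1(X^\sharp)$ is an index two subgroup of~$G(C)$.

An irreducible unitary representation of $G(C)$ of rank~$r$ either is induced from~$\Pi$ or remains irreducible on~$\Pi$. The representations of the first kind lie, up to conjugation, in a continuous image of $\Hom(\Pi,U(r/2))$; by Theorem~\ref{th.main}, they meet a bounded number of components.

The classes of the second kind form a two-sheeted covering of the subset of~$\cR$ fixed by the deck translation. The latter acts on~$\cS_F$ as the pull-back by the hyperelliptic involution of~$F$. By Theorem~\ref{th.degree}, the fixed subset is algebraic of bounded degree; hence, it has a bounded number of connected components. Passing to direct sums as in the proof of Theorem~\ref{th.main} completes the argument.\qed

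\end{document}
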